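# The Number of Stages of Explicit Runge–Kutta Methods with Prescribed Order and Weak Stage Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biswas, Ketcheson, Roberts, Seibold and Shirokoff proved that an explicit Runge–Kutta (RK) method of order $p\ge2$ and weak stage order $q$ has at least $p+q-1$ stages. We show that the minimum number of stages is $\Theta(p^{3/2}+q)$, and that their bound is attained exactly for all $q$ beyond a threshold of order $p^{3/2}$. The result is new already for $q=1$, where the known bounds were essentially linear from below and quadratic from above. For methods with distinct abscissas and $q=o(p^{3/2})$, the minimum is asymptotic to $\frac{\sqrt2}{3}p^{3/2}$. If abscissas may repeat, our upper and lower bounds differ by a factor $\sqrt2$.

## 1. Introduction

The cost of an explicit RK step is its number of stages. The classical order $p$ governs accuracy for nonstiff problems, and the weak stage order (WSO) $q$ governs order reduction for linear problems with time-dependent boundary data. Let $s(p,q)$ be the least number of stages of a real explicit RK method with order at least $p$ and WSO at least $q$. Let $s^*(p,q)\ge s(p,q)$ be the same minimum over methods whose abscissas are distinct. Every explicit method has WSO at least one, so determining $s(p,1)$ is the classical problem of attainable order.

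### 1.1. Previous work on the number of stages for classical order

The value of $s(p,1)$ is known for $p\le8$, and $s(p,1)\ge p+3$ for $p\ge8$ [4, 6]. Butcher [5] also gave a lower bound whose excess over $p$ grows logarithmically.

In the other direction, Gragg extrapolation uses $p^2/4+1$ stages for even $p$ [7, §II.9]. He and Huang recently reduced this to $(p^2-2p+8)/4$; see [8]. Individual orders admit better methods, such as Stepanov's 15-stage methods of order 10 [11]. To our knowledge, neither a superlinear lower bound nor a subquadratic construction was known.

### 1.2. Previous work on the number of stages for weak stage order

The theory of WSO was developed in [9, 2]. For explicit methods, the main theorem of Biswas et al. [1, §2.1] states that
$$s(p,q)\ge p+q-1\qquad(p\ge2).\tag{1.1}$$
They showed that (1.1) is sharp for $2\le p,q\le5$, and that $s(p,p)\le p^2$ for all $p\ge2$ [1, §3].

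### 1.3. Weak stage order and order conditions

An explicit method $(A,b)$ has $A$ strictly lower triangular. We put $c=Ae$, where $e$ is the vector of ones, and $C=\operatorname{diag}(c)$. The method has WSO at least $q$ if
$$b^\top A^j\tau^{(k)}=0\quad(j\ge0,\ 1\le k\le q),\qquad \tau^{(k)}=Ac^{k-1}-\tfrac1kc^k .$$
Let $P_m$ denote the polynomials of degree at most $m$. It suffices for WSO at least $q$ that a step of length one is exact for all problems
$$y'=z(y-\phi(t))+\phi'(t),\qquad y(0)=\phi(0),\qquad z\in\mathbb R,\ \phi\in P_q .\tag{1.2}$$
Indeed, the error for $\phi=t^k$ is $kz\,b^\top(I-zA)^{-1}\tau^{(k)}+k\,b^\top c^{k-1}-1$.

On polynomials define $(Xg)(x)=xg(x)$ and $(Tg)(x)=\int_0^xg$. These operators satisfy
$$XT-TX=T^2 .\tag{1.3}$$
Let $W$ be a word in two noncommuting letters, with length $|W|$. The order conditions [7, §II.2] of a method of order $p$ include
$$b^\top W(A,C)\,e=\int_0^1W(T,X)1\,dx\qquad(|W|<p).\tag{1.4}$$
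They belong to the trees in which each vertex has at most one child that is not a leaf.

For the symmetric form $\langle g_1,g_2\rangle=\int_0^1g_1(1-x)g_2(x)\,dx$, the adjoints of $T$ and $X$ are $T$ and $1-X$. So, if $\overleftarrow W$ is the reversed word,
$$\langle W(T,X)g_1,g_2\rangle=\langle g_1,\overleftarrow W(T,1-X)g_2\rangle .\tag{1.5}$$
We write $[x^j]g$ for the coefficient of $x^j$ in $g$. Implied constants in stage counts and dimensions are absolute.

### 1.4. Contributions and outline of this work

We prove:

- a lower bound of order $p^{3/2}$ on the number of stages (Theorem 2.2);
- a construction for all $p$ and $q$ which matches it, including the leading constant when the abscissas are distinct (Theorem 2.3);
- equality in (1.1) for every $p$ and all $q\ge C_0p^{3/2}$ (Theorem 2.4).

Several ingredients have precedents. Filtrations of the stage space and their duals appear in [10, 11, 8], and transposition of RK methods is discussed in [11]. Our correction step is a derivative-free form of Newton's iteration for power series [3]. Section 3.4 uses the invariant-subspace description of WSO from [1, 2]. The small-parameter argument in Section 4.2 is in the spirit of Viro's patchworking.

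Section 2 states the results and Section 3 constructs the methods. Two technical lemmas are proved in Section 4, and Section 5 lists what remains open.

## 2. Structural restrictions

The lower bound rests on the following lemma, whose proof is deferred to Section 4.1.

**Lemma 2.1.** *Let $A$ be strictly lower triangular and $C$ diagonal. Suppose that vectors $\ell,v$ satisfy $\ell^\top W(A,C)v=\int_0^1W(T,X)1\,dx$ for $|W|\le2N$. Put*
$$U_m=\operatorname{span}\{W(A,C)v:|W|\le m\}.$$
*Let $\mu=1$ if the diagonal entries of $C$ are distinct, and $\mu=2$ otherwise. Then:*

*(a) there is a linear map $\pi$ from $U_N$ onto $P_N$ with $\pi W(A,C)v=W(T,X)1$ for $|W|\le N$;*

*(b) $\dim U_N\ge\frac{2}{3\sqrt\mu}N^{3/2}-O(N)$.*

**Theorem 2.2 (Bound on the number of stages).** *For all $p\ge 2$ and $q\ge1$,*
$$s(p,q)\ge\tfrac13p^{3/2}-O(p),\qquad s^*(p,q)\ge\tfrac{\sqrt2}{3}p^{3/2}-O(p).$$

*Proof.* Take an $s$-stage method of order $p$ and let $N=\lfloor(p-1)/2\rfloor$. By (1.4), Lemma 2.1 applies with $\ell=b$ and $v=e$, giving $U_N$ and $\pi$. By (1.5), it also applies to $(A^\top,I-C)$ with $\ell=e$ and $v=b$, after the order of the stages is reversed. This gives a space $U_N^*$.

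For $u\in\ker\pi$ and $|W|\le N$, (1.4) yields $b^\top W(A,C)u=\int_0^1W(T,X)\pi u\,dx=0$. Thus $U_N^*$ is orthogonal to $\ker\pi$, and
$$s\ge\dim U_N^*+\dim U_N-(N+1)\ge\tfrac{4}{3\sqrt\mu}(p/2)^{3/2}-O(p).\qquad\square$$

The next two theorems are proved in Sections 3.3 and 3.4. All abscissas of the methods constructed there lie in $[0,1]$.

**Theorem 2.3 (Methods of arbitrary order and WSO).** *For all $p\ge2$ and $q\ge1$,*
$$s^*(p,q)\le\tfrac{\sqrt2}{3}p^{3/2}+O(p^{4/3})+2q .$$

**Theorem 2.4 (Equality in (1.1)).** *There is an absolute constant $C_0$ such that*
$$s(p,q)=s^*(p,q)=p+q-1\qquad\text{whenever } p\ge2 \text{ and } q\ge C_0p^{3/2}.$$

Together with (1.1), these theorems give our main result.

**Corollary 2.5.**

*(a) $s(p,q)=\Theta(p^{3/2}+q)$, uniformly in $p\ge2$ and $q\ge1$.*

*(b) The least $q_0$ such that (1.1) is an equality for all $q\ge q_0$ is $\Theta(p^{3/2})$.*

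*(c) If $p\to\infty$ and $q=o(p^{3/2})$, for instance $q=1$, $q=p-1$ or $q=p$, then*
$$\big(\tfrac13-o(1)\big)p^{3/2}\le s(p,q)\le s^*(p,q)=\big(\tfrac{\sqrt2}{3}+o(1)\big)p^{3/2}.$$

## 3. Construction of methods

Consider a smooth autonomous system $y'=f(y)$ with $y(0)=y_0$, and a step size $h$. Put $\eta(x)=y(xh)$, so that $\eta'=hf(\eta)$. For a stage $Y_i$ write $k_i=hf(Y_i)$. All quantities are expanded in powers of $h$, and linear maps act componentwise on vector-valued ones.

We append stages one at a time. Any expression $y_0+\sum_ja_jk_j$ with constant $a_j$ may serve as the next stage, and its abscissa is its *coefficient sum* $\sum_ja_j$.

A *dense output of order $n$* is an expression $u(x)=y_0+\sum_i\gamma_i(x)k_i$, with fixed polynomials $\gamma_i$ satisfying $\gamma_i(0)=0$ and $\sum_i\gamma_i(x)=x$, such that for every $f$:

- $u=\eta+O(h^{n+1})$;
- for every $m$, the coefficient of $h^m$ in $u$ has degree at most $m$ in $x$.

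For example, $y_0+xk_1$ is a dense output of order one.

### 3.1. A correction step

Once $u$ has order $n$, the next $n+2$ orders of $\eta-u$ obey a linear equation. Only words are needed to solve it.

**Lemma 3.1.** *Let $u$ be a dense output of order $n$, and let $n<n'\le2n+2$. Let $A$ be a strictly lower triangular $\nu\times\nu$ matrix and $C=\operatorname{diag}(c_1,\dots,c_\nu)$. Let $B:P_{n'-1}\to\mathbb R^\nu$, $\Gamma$ and $\Lambda$ be linear maps with*
$$\Gamma\,W(A,C)Bg=\Lambda\,W(T,X)g\qquad\text{whenever } |W|<n'-n \text{ and } |W|+\deg g<n'.\tag{3.1}$$
*Then $n'+\nu$ further stages yield combinations $\Xi=(\Xi_1,\dots,\Xi_\nu)$ of the $k_i$, with coefficient sums zero, such that*
$$\Gamma\,\Xi\equiv\Lambda(\eta'-u')\pmod{h^{n'+1}}.$$
*The new abscissas are $n'$ arbitrary distinct numbers together with $c_1,\dots,c_\nu$. Each new stage differs by $O(h^{n+1})$ from the value of $\eta$ at its abscissa. If $u=\eta$ for some problem and step size, then $\Xi=0$ in that case.*

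*Proof.* Let $r=hf(u)-u'$ and $J=f'(u)$. Then
$$r=\sum_{m>n}h^mr_m,\quad\deg r_m<m,\qquad J=\sum_{j\ge0}h^jJ_j,\quad\deg J_j\le j .$$
Append the stages $u(\xi)$ at $n'$ distinct points $\xi$. They give the values $r(\xi)$, with coefficient sums zero. The interpolant $\hat r\in P_{n'-1}$ of these values satisfies $\hat r=r+O(h^{n'+1})$. Next, for $i=1,\dots,\nu$, append
$$Y_i=u(c_i)+\sum_{j<i}a_{ij}\Xi_j,\qquad \Xi_i=hf(Y_i)-u'(c_i)-\hat r(c_i)+(B\hat r)_i .$$
By induction, $\Xi_i$ has coefficient sum zero and is $O(h^{n+1})$. If $u=\eta$, then $r=0$ and $\Xi=0$.

Put $\zeta=\eta'-u'$, so that $T\zeta=\eta-u=O(h^{n+1})$. Linearize $f$ about $u$. The remainders are $O(h^{2n+3})$, so modulo $h^{n'+1}$,
$$\zeta\equiv r+hJ(X)\,T\zeta,\qquad \Xi\equiv B\hat r+hJ(C)\,A\,\Xi .$$
Solve both congruences by iteration. For $m\le n'$, the coefficient of $h^m$ in $\zeta$ is a finite sum of terms $W(T,X)g$ multiplied by constant vectors. The coefficient in $\Xi$ is the same sum with $W(A,C)Bg$ in place of $W(T,X)g$. A term arising from $r_{m_0}$ has $\deg g<m_0$ and $|W|\le m-m_0$, where $m_0>n$. Hence (3.1) applies to every term. $\square$

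### 3.2. Dense output

The operators $T$ and $X$ act on $\bar P_D=\mathbb R[x]/(x^D)$, which we identify with $P_{D-1}$. Picard iteration reproduces $K$ orders on this space with $DK$ stages. The next lemma reduces the cost per order from $D$ to about $\sqrt D$. It is proved in Sections 4.2 and 4.3.

**Lemma 3.2.** *Let $1\le K\le D^{2/3}$ and let $S\subset\mathbb R$ be finite. For some $\nu\le K\sqrt D+O(D)$ there exist a strictly lower triangular $\nu\times\nu$ matrix $A$, a diagonal matrix $C$ with distinct diagonal entries in $(0,1)\setminus S$, and linear maps $B:\bar P_D\to\mathbb R^\nu$ and $\Gamma:\mathbb R^\nu\to\bar P_D$, such that*
$$\Gamma\,W(A,C)B=W(T,X)\quad\text{on }\bar P_D\qquad(|W|<K).$$

**Proposition 3.3.** *Any dense output of order one can be raised to order $N$ with at most $\frac23N^{3/2}+O(N^{4/3})$ further stages. Their abscissas are distinct, lie in $(0,1)$, and avoid any prescribed finite set. If the original dense output is exact for some problem and step size, then so is the new one.*

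*Proof.* Suppose $u$ has order $n<N$. Put $K=\min(\lfloor n^{2/3}\rfloor,N-n)$ and $D=n'=n+K$. Apply Lemma 3.1 with the data of Lemma 3.2 and with $\Lambda$ the identity. Then $u+T\Gamma\Xi$ agrees with $\eta$ through $h^{n'}$, and the added term has degree at most $n'$. So it is a dense output of order $n'$.

This step costs
$$n'+K\sqrt{n'}+O(n')=\int_n^{n'}\sqrt t\,dt+O(n)$$
stages, and $O(N^{1/3})$ steps reach order $N$. $\square$

The same count shows that the steps starting at orders $n\in[m,4m)$ add $O(m^{3/2})$ stages. By Lemma 3.1, these stages have errors $O(h^{m})$.

### 3.3. Methods of arbitrary order and WSO

*Proof of Theorem 2.3.* The method has three parts.

**Part 1: exactness for (1.2).** After the first stage, append $y_0+\xi k_1$ at $q$ distinct points $\xi\in(0,1)$. Let $\Phi(x)=\sum_{j=0}^q\Phi_jx^j$ interpolate $hf(y_0+xk_1)$ at these points and at $0$. The coefficient of $h^m$ in the interpolated function has degree less than $m$. Hence $\Phi_j=O(h^{j+1})$, and the interpolation error is $O(h^{q+2})$.

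Put $u_1=k_1$ and $u_2=\Phi_1/2$. Using a new point $\xi_j\in(0,1)$ each time, define
$$(j+1)u_{j+1}=\Phi_j+hf(y_0+\xi_jk_1+u_j)-\Phi(\xi_j)\qquad(2\le j<q).$$
By induction, $u_j=O(h^j)$, and $u_j$ has coefficient sum zero for $j\ge2$. So $u=y_0+\sum_{j=1}^qu_jx^j$ is a dense output of order one. It uses at most $2q$ stages.

Now take (1.2) with $h=1$, made autonomous by adding $t'=1$, and let $g=\phi'-z\phi\in P_q$. Then $\Phi(x)=z(y_0+xk_1)+g(x)$ exactly. Our definitions become $(j+1)u_{j+1}=zu_j+[x^j]g$ for $j\ge1$. This is the Taylor recursion for $\phi$, so $u=\phi$.

**Part 2: half the order.** Raise $u$ to order $n=\lfloor p/2\rfloor$ by Proposition 3.3.

**Part 3: the other half.** By Proposition 3.3, started from $y_0+xk_1$, there is an auxiliary method $(A_\circ,C_\circ)$ with a dense output of order $p-n$. Let $\gamma(x)$ be its vector of weights. The order conditions for dense output [7, §II.6], differentiated in $x$, give
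$$\gamma'(x)^\top W(A_\circ,C_\circ)e=W(T,X)1\qquad(|W|<p-n).$$
Define
$$A=A_\circ^\top,\qquad C=I-C_\circ,\qquad (Bg)_i=\langle\gamma_i',g\rangle,$$
and reverse the order of the indices so that $A$ is strictly lower triangular. By (1.5), for $|W|<p-n$,
$$e^\top W(A,C)Bg=\big\langle\gamma'^\top\overleftarrow W(A_\circ,I-C_\circ)e,\ g\big\rangle=\langle\overleftarrow W(T,1-X)1,g\rangle=\int_0^1W(T,X)g\,dx .$$
Thus Lemma 3.1 applies with $n'=p$, $\Gamma=e^\top$ and $\Lambda=\int_0^1$. The output $y_1=u(1)+e^\top\Xi$ equals $\eta(1)+O(h^{p+1})$, so the method has order $p$.

Parts 2 and 3 preserve exactness for (1.2), so the WSO is at least $q$. The abscissas can be kept distinct by Proposition 3.3. The number of stages is at most
$$2q+2\cdot\tfrac23(p/2)^{3/2}+O(p^{4/3}).\qquad\square$$

### 3.4. Methods with the minimum number of stages

*Proof of Theorem 2.4.* By (1.1), it suffices to construct a method with $s=p+q-1$ stages and distinct abscissas. For a stage $i$ write $\epsilon_i=Y_i-\eta(c_i)$ and $\dot\epsilon_i=k_i-\eta'(c_i)$.

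**Step 1: weights that cancel the stage errors.** Starting from $y_0+xk_1$, construct a dense output $u$ of order $p$ by Proposition 3.3. For each $l\ge0$ with $4^l<p$, let *class $l$* consist of the stages added by steps that start at an order in $[4^l,4^{l+1})$. It has $r_l=O(8^l)$ members, each with error $O(h^{4^l})$.

With $L_i$ the Lagrange polynomials on the abscissas of the class, put
$$u_l(x)=u(x)+\sum_{i\in\text{class }l}L_i(x)\,\big(Y_i-u(c_i)\big).$$
Then $u_l(c_i)=Y_i$ on the class, and $u_l(x)$ has coefficient sum $x$. The coefficient of $h^m$ in $u_l$ has degree at most $\theta_lm$, where $\theta_l=\max(1,\lceil r_l/4^l\rceil)=O(2^l)$. The same bound then holds for $f(u_l)$. So, modulo $h^{p+1}$, both $u_l-\eta$ and $hf(u_l)-\eta'$ have degree at most $\theta_lp$.

Enlarge class $l$ by stages $u_l(\xi)$, at new points $\xi\in(0,1)$, until it has at least $(\theta_l+2)p+2$ members. Let $\delta_i\ne0$ be the weights of the divided difference on all abscissas of the enlarged class. They annihilate polynomials of degree at most $(\theta_l+2)p$.

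The enlarged classes make up stages $2,\dots,M+1$, where $p\le M=O(p^{3/2})$. Summing over the classes gives
$$\sum_{i=2}^{M+1}\delta_ig(c_i)\epsilon_i=O(h^{p+1}),\qquad\sum_{i=2}^{M+1}\delta_ig(c_i)\dot\epsilon_i=O(h^{p+1})\qquad(g\in P_{2p}).\tag{3.2}$$
From now on assume $q\ge2M$.

**Step 2: the remaining abscissas.** Let $\Omega_{\rm old}=\prod_{i=2}^{M+1}(x-c_i)$, and define $\rho\in P_{M-1}$ by
$$\rho(c_i)=\big(c_i^p\,\delta_i\,\Omega_{\rm old}'(c_i)\big)^{-1}\qquad(2\le i\le M+1).$$
Choose a monic $H$ of degree $s-1-2M$ with simple roots in $(0,1)$, none of them a root of $\Omega_{\rm old}$. For small $\varepsilon>0$, the polynomial $\Omega_{\rm new}=\Omega_{\rm old}H+\varepsilon\rho$ has simple roots in $(0,1)$. None is a root of $\Omega_{\rm old}$, because $\rho(c_i)\neq0$.

Take these roots as $c_{M+2},\dots,c_s$. For $\Omega=\Omega_{\rm old}\Omega_{\rm new}$ we obtain
$$\frac1{c_i^p\,\Omega'(c_i)}=\frac{\delta_i}{\varepsilon}\qquad(2\le i\le M+1).\tag{3.3}$$
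For $M+2\le i\le q$ set $Y_i=u(c_i)$. These stages have errors $O(h^{p+1})$.

**Step 3: the last $p-1$ stages and the WSO.** Let $\lambda_0=e_1^\top$. For $1\le j<p$, let $\lambda_j$ be the row vector giving the coefficient of $x^j$ in the interpolant at $c_1,\dots,c_{q+j}$. Then
$$\lambda_j\,g(c)=[x^j]g\qquad(g\in P_q,\ 0\le j<p).$$
For $j\ge1$, the entry $\lambda_{j,q+j}$ is a nonzero multiple of $[x^j]\prod_{i<q+j}(x-c_i)$. It is nonzero because $c_1=0$ and all other abscissas are positive. We may therefore define rows $q+1,\dots,s$ of $A$ successively, and then $b$, by
$$\lambda_jA=\frac1j\lambda_{j-1}\quad(1\le j<p),\qquad b^\top=\sum_{j=0}^{p-1}\frac{\lambda_j}{j+1}.$$
The matrix $A$ is strictly lower triangular. Since $\lambda_jAe=\lambda_jc$, the new row sums are the prescribed abscissas.

The span of the $\lambda_j$ contains $b^\top$ and is invariant under right multiplication by $A$. Moreover $\lambda_0\tau^{(k)}=0$, and for $j\ge1$ and $k\le q$,
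$$\lambda_j\tau^{(k)}=\tfrac1j[x^{j-1}]x^{k-1}-\tfrac1k[x^j]x^k=0 .$$
So the WSO is at least $q$.

**Step 4: the order.** Let $\Omega_j=\prod_{i=2}^{q+j}(x-c_i)$. For $j\ge1$ and $2\le i\le M+1$, Lagrange's formula gives
$$\lambda_{j,i}=\frac1{c_i\,\Omega_j'(c_i)}\,[x^{j-1}]\frac{\Omega_j(x)}{x-c_i}.$$
Expanding $1/(x-c_i)$ in powers of $x$ shows that the last factor is $c_i^{-j}$ times a polynomial in $c_i$ of degree less than $j$. This polynomial does not depend on $i$. Also $1/\Omega_j'(c_i)=(\Omega/\Omega_j)(c_i)/\Omega'(c_i)$, and $\deg(\Omega/\Omega_j)=p-1-j$.

By (3.3), it follows that $\lambda_{j,i}=\delta_ig_j(c_i)$ for some $g_j\in P_{2p}$. By (3.2), the first $q$ stages therefore contribute only $O(h^{p+1})$ to $\lambda_j\epsilon$ and to $\lambda_j\dot\epsilon$.

We show by induction on $j$ that, modulo $h^{p+1}$,
$$\epsilon_{q+j}\equiv0,\qquad\lambda_jk\equiv[x^j]\eta'.$$
This is clear for $j=0$. For $j\ge1$, since $q\ge p$,
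$$\lambda_jY=\tfrac1j\lambda_{j-1}k\equiv[x^j]\eta\equiv\lambda_j\eta(c).$$
So $\lambda_j\epsilon\equiv0$. All contributions other than the last one vanish, hence $\epsilon_{q+j}\equiv0$. Then $\dot\epsilon_{q+j}\equiv0$ and $\lambda_j\dot\epsilon\equiv0$, which completes the induction.

Finally, $y_0+b^\top k\equiv y_0+\sum_{j<p}[x^{j+1}]\eta\equiv\eta(1)$, so the method has order $p$. $\square$

## 4. Proofs of the main lemmas

### 4.1. Proof of Lemma 2.1

(a) Suppose $\sum_{|W|\le N}\alpha_WW(A,C)v=0$, and let $g=\sum\alpha_WW(T,X)1\in P_N$. Multiplying the first sum by $\ell^\top g(C)$ gives $\int_0^1g^2=0$, so $g=0$. Hence $\pi$ is well defined, and $\pi U_m=P_m$ for $m\le N$.

(b) Let $Q_m=U_m\cap\ker\pi$ and $d_m=\dim U_m-\dim U_{m-1}$. Then $\dim Q_m-\dim Q_{m-1}=d_m-1$. On $U_{N-1}$ we have $\pi A=T\pi$ and $\pi C=X\pi$. So for $m\le N$, both $A$ and $C$ map $U_{m-1}$ into $U_m$ and $Q_{m-1}$ into $Q_m$.

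Fix $1\le n<N$. By (1.3),
$$(CA-AC-A^2)\,U_{n-1}\subset Q_{n+1}.\tag{4.1}$$
We shall prove that
$$n+2\le\mu\,d_nd_{n+1}+d_n+d_{n+1}.\tag{4.2}$$
This implies $\mu(d_n+1)(d_{n+1}+1)\ge n$, and hence $d_n+d_{n+1}\ge2\sqrt{n/\mu}-2$. Summing over $n$ then gives (b).

**Pivots.** Let $A$ be $s\times s$. Let $F_i$ be the space of vectors whose first $i$ entries vanish; it is invariant under $A$ and $C$. Call $i$ a *pivot* of a subspace $Z$ if $Z\cap F_{i-1}\ne Z\cap F_i$. Then $\dim(Z\cap F_i)$ is the number of pivots larger than $i$, and enlarging $Z$ only adds pivots.

Say that $i$ *enters at $m$* if it is a pivot of $U_m$ but not of $U_{m-1}$. Say that it *leaves at $m$* if it is a pivot of $Q_m$ but not of $Q_{m-1}$. Exactly $d_m$ indices enter at $m$, and $d_m-1$ leave.

Put $G_i^m=\pi(U_m\cap F_i)$ and $g_i^m=\dim G_i^m$. Then $g_i^m-g_i^{m-1}$ is the number of indices larger than $i$ entering at $m$, minus the number of those leaving at $m$. Consequently
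$$g_i^n-g_i^{n-1}\le x_i,\qquad g_i^{n+1}-g_i^n\le y_i,\tag{4.3}$$
where
$$x_i=\#\{j>i:\ j\text{ enters at }n\},\qquad y_i=1+\#\{j\le i:\ j\text{ leaves at }n+1\}.$$
*Mark* the indices that enter at $n$ or leave at $n+1$. There are at most $d_n+d_{n+1}-1$ of them.

**Unmarked runs.** Let $\mathcal I=\{i+1,\dots,j\}$ be a maximal run of unmarked indices. Write $x=x_i=x_j$ and $y=y_i=y_j$. For a subspace $Z$, let $Z^{\mathcal I}$ be the image of $Z\cap F_i$ in $F_i/F_j$. Its dimension is the number of pivots of $Z$ in $\mathcal I$. Hence
$$U_{n-1}^{\mathcal I}=U_n^{\mathcal I},\qquad Q_n^{\mathcal I}=Q_{n+1}^{\mathcal I},$$
and both spaces are invariant under $A$ and $C$. Let $V=U_n^{\mathcal I}/Q_n^{\mathcal I}$, which $\pi$ identifies with $G_i^n/G_j^n$. By (4.1), $CA-AC=A^2$ on $V$.

It follows that $\operatorname{ad}_C^k A=k!\,A^{k+1}$ on $V$, and this vanishes for large $k$. But $C$ is diagonalizable on $V$, and so is $\operatorname{ad}_C$. Therefore $A^2=\operatorname{ad}_CA=0$ on $V$. If the diagonal entries of $C$ are distinct, then $A$ is nilpotent and commutes with an operator having simple eigenvalues, so $A=0$ on $V$. In both cases
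$$\dim V\le\mu\kappa,\qquad\text{where }\ \kappa=\dim\ker(A|_V)=\dim(V/AV).$$

We bound $\kappa$ in two ways, using that $T$ is injective.

- The space $AV$ contains the classes of $TG_i^{n-1}$. So $\kappa\le g_i^n-g_i^{n-1}$.
- Suppose $u\in U_n\cap F_i$ represents an element of $\ker(A|_V)$. Then $Au-u'\in U_{n+1}\cap F_j$ for some $u'\in Q_n$, so $T\pi u\in G_j^{n+1}$. The polynomials $\pi u$ obtained in this way form a space of dimension $g_j^n+\kappa$. So $\kappa\le g_j^{n+1}-g_j^n$.

By (4.3), we conclude that $g_i^n-g_j^n=\dim V\le\mu\min(x,y)$.

**Counting.** The difference $x_i-y_i$ strictly decreases at every marked index, so different runs have different values of $x-y$. Assign to a run the lattice points $(x-t,y-t)$ with $0\le t<\min(x,y)$. These sets are disjoint and lie in $[1,d_n]\times[1,d_{n+1}]$. Hence the sum of $\min(x,y)$ over all runs is at most $d_nd_{n+1}$.

The sequence $g_i^n$ falls from $g_0^n=n+1$ to $g_s^n=0$, and it falls by at most one at each marked index. This proves (4.2). $\square$

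### 4.2. A polynomial satisfying two recurrences

Let $\mathcal W_l$ be the span of the operators $W(T,X)$ with $|W|\le l$, and let $\mathcal W_l=0$ for $l<0$. By (1.3),
$$XT^j=T^j(X+jT),\qquad\mathcal W_l=T\mathcal W_{l-1}+\{g(X):g\in P_l\}.\tag{4.4}$$

**Lemma 4.1.** *Let $1\le D\le\beta^2$, with $\beta$ a positive integer. There exist $w\in\bar P_D$ with $w(0)\ne0$, and a polynomial $\omega$ of degree $\beta$ with $\beta$ distinct roots in $(0,1)$, such that:*

*(a) $X\omega(X)w$ and $X^2\omega'(X)w$ belong to $T\mathcal W_\beta w$;*

*(b) $\mathcal W_{2\beta}w=\bar P_D$.*

*Proof.* Write $w=\sum_iw_ix^i/i!$. The coefficient of index $a$ in $T^{d-j}X^jw$ is $w_{a-d}$ times a monic polynomial in $a$ of degree $j$. This gives the following fact.

> $(*)$ If $\psi\in P_d$ and $\alpha$ is its coefficient of degree $d$, then the operator $w\mapsto(\psi(a)w_{a-d})_a$ lies in $\alpha X^d+T\mathcal W_{d-1}$.

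Let $\varepsilon>0$ be small and put $\varphi(i)=\sum_{j=1}^i\lceil\sqrt j\,\rceil$. We take $w_i=\varepsilon^{\varphi(i)}u_i$ for $0\le i\le\beta^2$, with $u_0=1$, and $w_i=0$ otherwise. We seek the $u_i$, together with $\mathbb R^2$-valued polynomials $\Pi_k$ of degree $k+1$ and leading coefficient $\ell_k=(-1)^k(1,k)$, such that
$$\sum_{k=0}^\beta\varepsilon^{k(k+1)/2}\,\Pi_k(a)\,w_{a-k}=0\qquad(0\le a\le\beta^2+\beta).\tag{4.5}$$
Apply $(*)$ with $d=k+1$ at index $a+1$. The two components of (4.5) then give (a) for
$$\omega(x)=\sum_{k=0}^\beta(-1)^k\varepsilon^{k(k+1)/2}x^k .$$

At $x=\varepsilon^{-k-1/2}$, the term of degree $k$ dominates this sum. So $\omega$ has $\beta$ distinct positive roots when $\varepsilon$ is small. The substitution $x\mapsto Lx$ only rescales $X$ and $T$, so it preserves (a) and (b). For large $L$ it moves the roots into $(0,1)$. It remains to solve (4.5) and to prove (b).

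**The limit system.** In (4.5), the exponent of $\varepsilon$ in term $k\le a$ exceeds that in term $k-1$ by $k-\lceil\sqrt{a-k+1}\,\rceil$. This quantity is strictly increasing in $k$. Let
$$S_k=\{a\in\mathbb Z:\ k^2-k<a<k^2+k\},$$
which has $2k-1$ elements for $k\ge1$. If $a\in S_k$, the smallest exponent occurs exactly in terms $k-1$ and $k$. If $a=k^2+k$, it occurs only in term $k$.

Divide each equation by its lowest power of $\varepsilon$. The resulting polynomial system reduces at $\varepsilon=0$ to the blocks
$$\Pi_{k-1}(a)u_{a-k+1}+\Pi_k(a)u_{a-k}=0\quad(a\in S_k),\qquad\Pi_k(k^2+k)\,u_{k^2}=0,\tag{4.6}$$
for $0\le k\le\beta$, where $S_0$ is empty.

**A solution of (4.6).** We take $\Pi_k(t)=(t-k^2-k)R_k(t)$, starting with $R_0=\ell_0$. Suppose that the two components of $R_{k-1}$ are coprime. The map
$$R\mapsto\det(R_{k-1},R),\qquad P_{k-1}\times P_{k-1}\to P_{2k-2},$$
has kernel $\mathbb RR_{k-1}$, so it is onto. Since $\det(\ell_{k-1},\ell_k)=-1$, there is therefore an $R_k$ of degree $k$, with leading coefficient $\ell_k$, such that
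$$\det(R_{k-1},R_k)=-\prod_{a\in S_k}(t-a).$$
By adding a constant multiple of $R_{k-1}$, we arrange that $R_k(a)\ne0$ for all $a\in S_k$. The components of $R_k$ are then coprime, because a common root would have to lie in $S_k$.

For $a\in S_k$, the vectors $\Pi_{k-1}(a)$ and $\Pi_k(a)$ are nonzero and parallel. So (4.6) determines nonzero values $u_i$ for $(k-1)^2<i\le k^2$.

**Perturbation.** The new unknowns in block $k$ are these $u_i$ and the non-leading coefficients of $\Pi_k$. With this grouping, the Jacobian of (4.6) is block triangular. Its diagonal block for $k=0$ is the identity. For $k\ge1$, the diagonal block has $4k$ rows and $4k+1$ columns.

Let $(\dot\Pi,\dot u)$ lie in the kernel of such a block. The last equation gives $\dot\Pi=(t-k^2-k)\dot R$ with $\deg\dot R\le k-1$. The other equations show that $\det(R_{k-1},\dot R)$ vanishes on $S_k$. Its degree is at most $2k-2$, so it vanishes identically, and $\dot R\in\mathbb RR_{k-1}$. The same equations then determine $\dot u$ recursively from $\dot R$.

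Thus the kernel has dimension at most one, and the Jacobian is onto. By the implicit function theorem, (4.5) has real solutions for all small $\varepsilon$, and they converge to our solution of (4.6).

**Proof of (b).** By $(*)$, the space $\mathcal W_{2\beta}w$ contains every element with coefficients
$$\sum_{d=0}^{2\beta}\varepsilon^{d^2/4}\,\psi_d(a)\,w_{a-d}\qquad(0\le a<D),\qquad\psi_d\in P_d .$$
For $1\le d\le a$, the exponent of $\varepsilon$ in term $d$ exceeds that in term $d-1$ by
$$\tfrac d2-\tfrac14-\lceil\sqrt{a-d+1}\,\rceil .$$
This quantity is never zero and increases with $d$. It is negative exactly when $a\ge a_d:=d+(\lceil d/2\rceil-1)^2$.

Put $a_0=0$. Then the smallest exponent occurs only in the term $d=d(a)$ defined by $a_d\le a<a_{d+1}$, and $d(a)\le2\beta$ because $a<\beta^2$. We have $a_{d+1}-a_d=d$ for even $d\ge2$, and $a_{d+1}-a_d=1$ otherwise. So each $d$ occurs for at most $d+1$ values of $a$.

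Divide each coefficient by its lowest power of $\varepsilon$. As $\varepsilon\to0$, the resulting linear map of $(\psi_d)_d$ converges to
$$(\psi_d)_d\mapsto\big(\psi_{d(a)}(a)\,u_{a-d(a)}\big)_a .$$
This map is onto, by interpolation and because the $u_i$ are nonzero. Hence the map is also onto for small $\varepsilon$. $\square$

### 4.3. Proof of Lemma 3.2

A *$(D,K)$-ladder* is a sequence of triples $(\lambda_i,c_i,m_i)$, $1\le i\le\nu$. Here $\lambda_i$ is a linear functional on $\bar P_D$, the *nodes* $c_i\in(0,1)$ are distinct, and $1\le m_i\le K$. We require:

1. If $m_i>1$, then $\lambda_iT$ and $\lambda_i(X-c_i)$ lie in $\operatorname{span}\{\lambda_j:\ j<i,\ m_j\ge m_i-1\}$.
2. The $\lambda_i$ with $m_i=K$ span the dual space of $\bar P_D$.

Let $\sigma(D,K)$ be the least number such that ladders of at most this length exist with nodes outside any prescribed finite set.

**From ladders to matrices.** Let the $i$-th rows of $\hat A$ and of $\hat C-\operatorname{diag}(c)$ hold the coefficients in condition 1, or be zero if $m_i=1$. Let $\hat B$ have rows $\lambda_i$. Induction on $|W|$, removing the leftmost letter, gives
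$$e_i^\top W(\hat A,\hat C)\hat B=\lambda_iW(T,X)\qquad(|W|<m_i).$$
By condition 2, $\hat B$ has a left inverse $\hat\Gamma$ that uses only the indices with $m_i=K$. Hence $\hat\Gamma W(\hat A,\hat C)\hat B=W(T,X)$ for $|W|<K$.

The matrix $\hat C$ is lower triangular with distinct diagonal entries, so a lower triangular similarity diagonalizes it. This similarity keeps $\hat A$ strictly lower triangular. It therefore suffices to prove that
$$\sigma(D,K)\le K\sqrt D+O(D)\qquad(K\le D^{2/3}).\tag{4.7}$$

**Elementary bounds.** Any basis of the dual space gives $\sigma(D,1)\le D$. Replacing $m_i$ by $\min(m_i,K')$ shows that $\sigma$ is nondecreasing in $K$. Concatenating two ladders, with the values $m_i$ of the second raised by $K_1$, gives
$$\sigma(D,K_1+K_2)\le\sigma(D,K_1)+\sigma(D,K_2).$$
In particular, $\sigma(D,K)\le DK$.

**The main recursion.** Let $\beta=\lceil\sqrt D\,\rceil$ and $D'=\min(D,K+2\beta)$. We claim that
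$$\sigma(D,K)\le\sigma(D',K)+\beta(K+2\beta).\tag{4.8}$$
Begin with a $(D',K)$-ladder, and regard its functionals as functionals on $\bar P_D$. As we append triples, let $H^m$ denote the span of the $\lambda_i$ chosen so far with $m_i\ge m$. From the start, $[x^j]\in H^K$ for all $j<D'$.

Take $w$ and $\omega$ from Lemma 4.1. For each $j=0,\dots,K+2\beta-1$, choose a small $\theta_j$ such that $\omega+\theta_jx\omega'$ has $\beta$ distinct roots $\xi_1,\dots,\xi_\beta$ in $(0,1)$. We suppress their dependence on $j$. The polynomials $\omega$ and $x\omega'$ have no common root, so any given number is a root for at most one value of $\theta_j$. Hence these roots can avoid all earlier nodes and the prescribed set.

Put $\xi_0=0$, $\omega_{-1}=1$ and $\omega_a=(x-\xi_0)\cdots(x-\xi_a)$. For $-1\le a\le\beta$ and $1\le m\le K$, write $l=m-j+2\beta-1$ and define
$$G_{j,a}^m=T^j\Big(T\mathcal W_{l-1}w+\{g(X)w:\ g\in P_l,\ \omega_a\text{ divides }g\}\Big),$$
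where $P_l=0$ for $l<0$. These spaces increase with $m$. By (4.4) and Lemma 4.1(a),
$$G_{j,-1}^m=T^j\mathcal W_lw,\qquad G_{j,\beta}^m=T^{j+1}\mathcal W_{l-1}w=G_{j+1,-1}^m .$$
So the families $G_{j,a}$, ordered lexicographically in $(j,a)$, form a decreasing chain. The first family has $G^m=\bar P_D$ for all $m$, by Lemma 4.1(b). The last family has $G^K=0$.

We move along this chain and maintain the inclusions
$$(G^m)^\perp\subset H^m\qquad(1\le m\le K).$$
They hold trivially at the start, and at the end they give condition 2.

Consider the step from $G=G_{j,a-1}$ to $\widetilde G=G_{j,a}$, and let $g_0=T^j\omega_{a-1}(X)w$. For each $m$, either $G^m=\widetilde G^m$ or $G^m=\widetilde G^m+\mathbb Rg_0$. By (4.4),
$$(X-\xi_a)G^{m-1}+TG^{m-1}\subset\widetilde G^m\qquad(2\le m\le K).\tag{4.9}$$

If $a=0$, no new triple is needed. Indeed, either $j\ge D$ and $g_0=0$, or the functional $[x^j]\in H^K$ vanishes on $\widetilde G^m$ but not on $g_0=T^jw$.

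If $a\ge1$, let $m^*$ be the largest $m$ with $G^m\ne\widetilde G^m$; if there is none, do nothing. Choose $\lambda$ vanishing on $\widetilde G^{m^*}$ with $\lambda g_0=1$, and append $(\lambda,\xi_a,m^*)$. If $m^*>1$, then (4.9) shows that $\lambda T$ and $\lambda(X-\xi_a)$ lie in $(G^{m^*-1})^\perp\subset H^{m^*-1}$. So condition 1 holds. For $m\le m^*$ we have $(\widetilde G^m)^\perp\subset(G^m)^\perp+\mathbb R\lambda$, so the inclusions are maintained.

At most $\beta$ triples are appended for each $j$, which proves (4.8).

**Conclusion.** Take $K=\beta$ in (4.8) and use $\sigma(D',\beta)\le3\beta^2$. This gives $\sigma(D,\beta)\le6\beta^2$. By subadditivity and monotonicity,
$$\sigma(D,K)=O(K\sqrt D+D)\qquad\text{for all } D \text{ and } K.$$
Now let $K\le D^{2/3}$. Then $D'=O(D^{2/3})$, and the last bound gives $\sigma(D',K)=O(D)$. A second use of (4.8) yields (4.7). $\square$

## 5. Conclusions and outlook

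An explicit RK method of order $p$ and WSO $q$ needs $\Theta(p^{3/2}+q)$ stages. The bound $p+q-1$ of Biswas et al. is therefore far from sharp in the range $q\approx p$ relevant to order reduction, and it becomes exact once $q$ exceeds a constant multiple of $p^{3/2}$. Their upper bound $s(p,p)\le p^2$ improves to $(\frac{\sqrt2}{3}+o(1))p^{3/2}$, which is asymptotically optimal among methods with distinct abscissas.

We have not determined the leading constant when abscissas may repeat. The factor $\sqrt2$ is lost at one point of Section 4.1, where a repeated abscissa permits $A^2=0$ with $A\ne0$ on $V$. We conjecture that $s(p,1)\sim\frac{\sqrt2}{3}p^{3/2}$ as well. As numerical evidence only, $\lceil\frac{\sqrt2}{3}p^{3/2}\rceil$ equals $1,2,3,4,6,7,9,11$ for $p=1,\dots,8$, which are the known values of $s(p,1)$. For $p=10$ it equals $15$, the number of stages in [11]. The best value of $C_0$ in Theorem 2.4 is also open.

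Our constructions are existence proofs. They use tightly clustered abscissas, and we have no useful bounds on their coefficients. Whether well-conditioned methods with $O(p^{3/2})$ stages exist remains to be studied.
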